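\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{enumerate}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Oi}{\mathcal{O}_\infty}
\newcommand{\EG}{\underline{E}\Gamma}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\id}{id}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
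\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Cocycle Actions, G-kernels and Proper Classifying Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gir\'on Pacheco, Izumi and Pennig identified the outer cocycle actions of a torsion-free amenable group $\Gamma$ with finite $B\Gamma$ on a strongly self-absorbing Kirchberg algebra with a homotopy set. We extend this classification to groups with torsion by working over the classifying space for proper actions. Our theorem applies to every countable exact group, every scalar lifting obstruction and every separable unital or stable $C^*$-algebra, which need be neither simple nor nuclear. It classifies the actions that absorb a model action on $\Oi$. On unital Kirchberg algebras these are precisely the amenable outer ones. The proof rests on a uniqueness theorem for Toeplitz--Pimsner algebras with arbitrary separable coefficients.
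\end{abstract}

\maketitle

\section*{Introduction}
A cocycle action of a discrete group $\Gamma$ on a unital $C^*$-algebra $A$ is a family of automorphisms that compose correctly up to unitaries, subject to an associativity condition. If associativity is only required up to a scalar $3$-cocycle $\omega$, one obtains the liftings of $\Gamma$-kernels
\[
  \Gamma \to \Out(A)
\]
with lifting obstruction $[\omega]$. We call these \emph{$\omega$-actions}. By the work of Connes, Jones and Ocneanu, the class $[\omega]$ determines an injective kernel of an amenable group on the hyperfinite II$_1$ factor (see \cite{Oc}).

On $C^*$-algebras there are further invariants, which come from topology. Izumi conjectured in \cite{Iz10} that the outer actions of a torsion-free amenable group on a stable Kirchberg algebra $A$ are classified by $[B\Gamma,B\Aut(A)]$. After work of Izumi and Matui on poly-$\Z$ groups \cite{IM21}, this was deduced from theorems of Meyer \cite{Me} and of Gabe and Szab\'o \cite{GS}, and Izumi applied it to $\Gamma$-kernels in \cite{Iz23}.

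Gir\'on Pacheco, Izumi and Pennig \cite{GIP} interpret cocycle actions as cohomology classes with coefficients in the crossed module $\cG_A=(U(A)\to\Aut(A))$. They construct a transformation
\begin{equation}\label{eqn:GIP}
  H^1_{ff}(\Gamma,\cG_A)\to[B\Gamma,B^D\cG_A]\cong[B\Gamma,\cB\Aut_0(A\otimes\bK)]\ ,
\end{equation}
whose domain is the set of outer cocycle actions up to cocycle conjugacy. By \cite[Theorem 4.19]{GIP} it is a group isomorphism if $A$ is a strongly self-absorbing Kirchberg algebra and $\Gamma$ is amenable and torsion-free with a finite model for $B\Gamma$. Pennig and Tridimas \cite{PT} have since proved that $B^D\cG_A$ is an infinite loop space for strongly self-absorbing $A$. For finite groups, Gir\'on Pacheco and Szab\'o \cite{GPS} classify kernels with the Rokhlin property, and Kamikawa \cite{Ka} computes homotopy groups of equivariant automorphism groups of Kirchberg algebras.

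Two simple examples show that \eqref{eqn:GIP} has to be modified before its hypotheses can be removed. The group $\Z/2$ has many outer actions on $\cO_2$ \cite{Iz04}, although the target of \eqref{eqn:GIP} is then a point. And all rotations of the circle give homotopic automorphisms of $C(\bT)\otimes\Oi$, although they act differently on its ideals. We deal with the first example by passing from $B\Gamma$ to the classifying space for proper actions $\EG$. We deal with the second by declaring the approximately inner automorphisms to be an open subgroup of $\Aut(A)$. The latter change has no effect on the invariant if $A$ is a Kirchberg algebra.

In this paper we show that these two changes suffice. Let $\Gamma$ be a countable exact group and let $A$ be a separable $C^*$-algebra that is unital or stable. We write $H^1_{\delta,\omega}(\Gamma,\cG_A)$ for the set of cocycle conjugacy classes of $\omega$-actions on $A$ that tensorially absorb a certain model action $\delta$ on $\Oi$. For amenable $\Gamma$ the model is the quasi-free action given by infinitely many copies of the regular representation. Our main result, Theorem~\ref{thm:main}, states that pulling back to $\EG$ is a bijection
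\begin{equation}\label{eqn:intromain}
  H^1_{\delta,\omega}(\Gamma,\cG_A)\xrightarrow{\ \cong\ }H^1_{\delta,\omega}(\Gamma\ltimes\EG,\cG_A)\ .
\end{equation}
The right hand side consists of locally trivial $\omega$-twisted equivariant bundles over $\EG$ with fibre $A$, in which each of the finite stabilisers acts on its fibre by an action absorbing $\delta$. For $\omega=1$ and unital $\Oi$-stable $A$ we rewrite \eqref{eqn:intromain} in Theorem~\ref{thm:homotopy} as a bijection
\begin{equation}\label{eqn:introhomotopy}
  H^1_{\delta,1}(\Gamma,\cG_A)\xrightarrow{\ \cong\ }[\EG,B_\Gamma\cG_A]^\Gamma
\end{equation}
onto an equivariant homotopy set.

If $A$ is a unital Kirchberg algebra, then absorbing $\delta$ is equivalent to being amenable and outer. In particular
\[
  H^1_{ff}(\Gamma,\cG_A)\cong[\EG,B_\Gamma\cG_A]^\Gamma
\]
for \emph{every} countable amenable group and \emph{every} unital Kirchberg algebra, and \eqref{eqn:intromain} also classifies all injective $\Gamma$-kernels in this generality (Corollary~\ref{cor:Kirchberg}). For torsion-free groups we get back the map \eqref{eqn:GIP}. Exactness cannot be dropped from the classification of amenable actions on unital algebras, because other groups have no such actions \cite[Corollary 3.6]{OS}. We do not classify the actions of finite groups. They are the coefficients of the theory, as in the Baum--Connes conjecture.

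The closest earlier argument is Meyer's \cite[Section 3]{Me}. He recovers the $KK^\Gamma$-class of an action from its bundle by tensoring over $\EG$ with the proper algebra $P$ of Higson and Kasparov, and he turns the result into a Kirchberg algebra with the construction of Pimsner and Kumjian. For amenable $\Gamma$, Kirchberg algebras and $\omega=1$, the injectivity of \eqref{eqn:intromain} can be deduced from \cite[Proposition 3.4]{Me} and \cite{GS}. We borrow both of Meyer's steps. However, our coefficient algebras are not classified by $KK$-theory, so we need to produce isomorphisms directly. The new ingredient is Theorem~\ref{thm:weak}: after tensoring with $\Oi$, the relevant Toeplitz algebra depends on its correspondence only up to weak equivalence. The classification of Gabe and Szab\'o is then applied only to auxiliary algebras built from $\Gamma$-spaces and from $P$.

Section~\ref{sec:prelim} introduces $\omega$-actions and cocycles over $\Gamma$-spaces. The results on Toeplitz algebras are proved in Section~\ref{sec:Toeplitz}, and the model action is discussed in Section~\ref{sec:model}. Section~\ref{sec:main} contains the proof of \eqref{eqn:intromain}. In Section~\ref{sec:classifying} we derive \eqref{eqn:introhomotopy} and its consequences for Kirchberg algebras. Homotopy invariance of locally trivial cocycles is checked in Appendix~\ref{appendix}.

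\section{Preliminaries}\label{sec:prelim}
We fix a countable discrete group $\Gamma$ and $\omega\in Z^3(\Gamma,\bT)$. Tensor products are minimal, $A^s=A\otimes\bK$, and $e_{11}\in\bK$ is a rank one projection. The algebras $\bK$ and $\Oi$ carry the trivial action. We write $B_\infty=\ell^\infty(B)/c_0(B)$, and
\[
  F(B)=(B_\infty\cap B')/\operatorname{Ann}(B)
\]
for the central sequence algebra. The symbol $\approx$ denotes approximate unitary equivalence of $*$-homomorphisms by multiplier unitaries. Let $C$ be separable and $\Oi$-stable. Then $\id_C\otimes1_{\Oi}$ is approximately unitarily equivalent to an isomorphism \cite{TW}, so that for maps into $C$
\begin{equation}\label{eqn:cancel}
  \phi\otimes1_{\Oi}\approx\psi\otimes1_{\Oi}\quad\Longrightarrow\quad\phi\approx\psi\ .
\end{equation}

\subsection{Anomalous actions}
\begin{definition}
An \emph{$\omega$-action} $(\beta,u)$ on a $C^*$-algebra $B$ consists of automorphisms $\beta_g$ and unitaries $u_{g,h}\in UM(B)$ with
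\[
  \beta_g\beta_h=\Ad_{u_{g,h}}\beta_{gh}\ ,\qquad
  \beta_g(u_{h,k})u_{g,hk}=\omega_{g,h,k}\,u_{g,h}u_{gh,k}\ .
\]
A \emph{cocycle conjugacy} $(\varphi,w)\colon(B,\beta,u)\to(B',\beta',u')$ consists of an isomorphism $\varphi\colon B\to B'$ and unitaries $w_g\in UM(B')$ with
\begin{equation}\label{eqn:cc}
  \varphi\beta_g=\Ad_{w_g}\beta'_g\varphi\ ,\qquad
  \varphi(u_{g,h})=w_g\beta'_g(w_h)u'_{g,h}w_{gh}^*\ .
\end{equation}
\end{definition}

We often omit $u$ from the notation. The tensor product of an action and an $\omega$-action is an $\omega$-action. An $\omega$-action induces a genuine action of $\Gamma$ on $F(B)$. It also defines a genuine action on $B$ of the free group $\bF$ on the set $\Gamma$, and the words \emph{equivariant} and \emph{invariant} refer to this action. The next lemma lets us apply intertwining arguments for $\bF$ to $\omega$-actions.

\begin{lemma}\label{lem:limit}
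Let $\iota\colon(B,\beta,u)\to(B',\beta',u')$ be a nondegenerate equivariant $*$-homomorphism with $\iota(u_{g,h})=u'_{g,h}$. Let $z_n\in UM(B')$ be such that $\Ad_{z_n}\iota$ converges pointwise to an isomorphism $\varphi$, and $z_n\beta'_g(z_n^*)$ converges strictly to a unitary $w_g$ for each $g$. Then $(\varphi,w)$ is a cocycle conjugacy.
\end{lemma}
\begin{proof}
The pair $(\Ad_{z_n}\iota,\,z_n\beta'_\bullet(z_n^*))$ satisfies \eqref{eqn:cc}, because
\[
  z_n\,\beta'_g\beta'_h(z_n^*)\,u'_{g,h}\,\beta'_{gh}(z_n)\,z_n^*=z_nu'_{g,h}z_n^*\ .
\]
Multiply the second equation of \eqref{eqn:cc} by $z_n\iota(b)z_n^*$ for $b\in B$, and pass to the limit in both equations.
\end{proof}

In the situation of the lemma we call $\iota$ an \emph{approximate cocycle conjugacy}.

\begin{lemma}\label{lem:stable}
If $B$ is stable, then there is a cocycle conjugacy $(\varphi,w)$ from $\beta$ to $\beta\otimes\id_\bK$ with $\varphi\approx(b\mapsto b\otimes e_{11})$.
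\end{lemma}
\begin{proof}
Write $B=B_0\otimes\bK$ and choose an isometry $V\in1\otimes M(\bK\otimes\bK)$ with range projection $1\otimes e_{11}$. Put $\varphi(b)=V^*(b\otimes e_{11})V$ and $w_g=V^*(\beta_g\otimes\id)(V)$. Then \eqref{eqn:cc} holds since $VV^*$ is invariant and commutes with $u_{g,h}\otimes1$. The last claim holds since every isometry of a Hilbert space is a strong limit of unitaries.
\end{proof}

\subsection{Cocycles over $\Gamma$-spaces}
Let $A,A'$ be separable $C^*$-algebras and let $Z$ be a second countable locally compact Hausdorff $\Gamma$-space. A family of isomorphisms $\theta_z\colon A\to A'$, $z\in Z$, is \emph{flat} if it is point-norm continuous and its class modulo $\approx$ is locally constant. Let $\Aut^\flat(A)$ be the group $\Aut(A)$, topologised so that the approximately inner automorphisms with their point-norm topology form an open subgroup. Flat families of automorphisms are the continuous maps into $\Aut^\flat(A)$.

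\begin{definition}\label{def:cocycle}
An \emph{$\omega$-cocycle over $Z$ with fibre $A$} is an $\omega$-action $(\sigma,u)$ on $C_0(Z,A)$ of the form
\[
  \sigma_g(f)(z)=\sigma_{g,z}(f(g^{-1}z))
\]
with flat families $(\sigma_{g,z})_{z\in Z}$. An \emph{isomorphism} of $\omega$-cocycles is a cocycle conjugacy $(\theta,w)$ such that $\theta(f)(z)=\theta_z(f(z))$ for a flat family $(\theta_z)$.
\end{definition}

For $\omega=1$ these are the continuous $1$-cocycles of the groupoid $\Gamma\ltimes Z$ with values in $UM(A)\to\Aut^\flat(A)$, and isomorphic means cohomologous. Cocycles can be pulled back along equivariant maps. The pullback of an $\omega$-action $\alpha$ from the point to $Z$ is denoted by $\alpha_Z$. Evaluation at $z$ gives an $\omega$-action of the stabiliser $\Gamma_z$ on $A$, called the \emph{isotropy action}. We say that $\sigma$ is \emph{locally trivial} if $Z$ is covered by invariant open sets on each of which $\sigma$ is isomorphic to a pullback from a countable discrete $\Gamma$-space.

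From now on $X$ is a second countable locally compact $\Gamma$-CW model for $\EG$. One is obtained as the mapping telescope of an exhaustion of a countable model by cocompact subcomplexes. The space $X$ is contractible and the projections $p_1,p_2\colon X\times X\to X$ are equivariantly homotopic. We prove the following in Appendix~\ref{appendix}.

\begin{prop}\label{prop:symmetric}
If $\sigma$ is a locally trivial $\omega$-cocycle over $X$, then $p_1^*\sigma\cong p_2^*\sigma$.
\end{prop}

\section{Toeplitz algebras associated to anomalous actions}\label{sec:Toeplitz}
Let $B$ be a separable $C^*$-algebra. A \emph{correspondence} over $B$ is a countably generated Hilbert $B$-module $E$ with a nondegenerate left action of $B$. Let $B^+$ be $B$ with a new unit adjoined, let $(e_k)$ be the standard basis of $\ell^2$, and regard
\[
  E^+=\ell^2\otimes(B^+\oplus E)
\]
as a correspondence over $B^+$. We denote its Toeplitz--Pimsner algebra \cite{Pi} by $\cT^+(E)$. This is the universal unital $C^*$-algebra generated by $B^+$ and a \emph{representation} $S$ of $E^+$, that is, a bimodule map with $S(\xi)^*S(\eta)=\langle\xi,\eta\rangle$. The monomials
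\begin{equation}\label{eqn:monomial}
  S(\xi_1)\cdots S(\xi_k)\,b\,S(\eta_l)^*\cdots S(\eta_1)^*\ ,\qquad b\in B^+,\quad k,l\geq0\ ,
\end{equation}
span a dense subspace. Let $\cT(E)$ be the subalgebra generated by $B$ and $S(\ell^2\otimes(B\oplus E))$. It is the ideal of $\cT^+(E)$ generated by $B$, and it contains $B$ nondegenerately. It is also the Toeplitz--Pimsner algebra of $\ell^2\otimes(B\oplus E)$, so it acts faithfully on the Fock module of this correspondence. Consequently $\cT(E\otimes C)=\cT(E)\otimes C$ for separable $C$. We refer to \cite[Section 4.6]{BO} for these algebras.

Suppose $\bF$ acts on $B$ by $\beta$. We call $E$ \emph{equivariant} if it is equipped with linear bijections $V_g$, $g\in\Gamma$, such that $V_g(a\xi b)=\beta_g(a)V_g(\xi)\beta_g(b)$ and $\langle V_g\xi,V_g\eta\rangle=\beta_g\langle\xi,\eta\rangle$. Then $\beta$ extends to $\cT^+(E)$ through the maps $1\otimes(\beta_g\oplus V_g)$.

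\subsection{A uniqueness theorem}
In this subsection all actions of $\bF$ are denoted by $\beta$. They are allowed to be trivial. Let $v_1,v_2,\dots$ be the generators of $\Oi$.

Let $\phi,\psi\colon C\to M$ be unital equivariant $*$-homomorphisms, with $C$ separable. We write $\phi\approx_\bF\psi$ if there are unitaries $z_n\in M$ with $\Ad_{z_n}\phi\to\psi$ and $\|\beta_g(z_n)-z_n\|\to0$ for all $g$. We say that $\phi$ \emph{dominates} $\psi$ if for every $\varepsilon>0$, any finitely many $x\in C$ and any finitely many $g\in\Gamma$ there are $c_1,\dots,c_m\in M$ with
\[
  \Big\|\sum_jc_j^*\phi(x)c_j-\psi(x)\Big\|<\varepsilon\ ,\qquad
  \Big\|\sum_jc_j^*\beta_g(c_j)-1\Big\|<\varepsilon\ .
\]
In this case a sequence of elements $\sum_jc_j\otimes v_j$ defines an isometry $s\in(M\otimes\Oi)_\infty$ with $s^*(\phi(x)\otimes1)s=\psi(x)\otimes1$ and $s^*\beta_g(s)=1$. It follows that
\begin{equation}\label{eqn:intertwiner}
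  (\phi(x)\otimes1)s=s(\psi(x)\otimes1)\ ,\qquad\beta_g(s)=s\ .
\end{equation}

The next proof combines a homotopy argument of Phillips \cite{Ph} with the $2\times2$ matrix trick as used by Gabe \cite{Ga}.

\begin{lemma}\label{lem:homotopy}
Let $(\phi_t)_{t\in[0,1]}$ be a point-norm continuous path of unital equivariant $*$-homomorphisms $C\to M$, any two of which dominate each other. Then $\phi_0\otimes1_{\Oi}\approx_\bF\phi_1\otimes1_{\Oi}$.
\end{lemma}
\begin{proof}
Let $n\geq1$ and $t_i=i/n$. Choose nonzero projections $p_0,\dots,p_n$ and $q_1,\dots,q_n$ in $\Oi$ with total sum $1$ and with $K_0$-classes $[p_i]=1$ and $[q_i]=-1$. Put
\begin{align*}
  \psi&=\phi_0\otimes p_0+\sum_{i=1}^n\phi_{t_i}\otimes(q_i+p_i)\ ,\\
  \psi'&=\sum_{i=0}^{n-1}\phi_{t_i}\otimes(p_i+q_{i+1})+\phi_1\otimes p_n\ .
\end{align*}
The difference $\psi-\psi'=\sum_i(\phi_{t_i}-\phi_{t_{i-1}})\otimes q_i$ tends to zero pointwise as $n\to\infty$. By symmetry it therefore suffices to conjugate $\phi_0\otimes1$ to $\psi$ by an invariant unitary of $(M\otimes\Oi)_\infty$.

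Let $N$ be the $C^*$-algebra of invariant elements of $M_2((M\otimes\Oi)_\infty)$ that commute with the range of $(\phi_0\otimes1)\oplus\psi$. It contains the projections
\[
  f=1\oplus0\ ,\qquad f_0=0\oplus p_0\ ,\qquad f_i=0\oplus(q_i+p_i)\quad(1\leq i\leq n)\ .
\]
Since $fNf$ contains $\Oi$ unitally, $f$ is properly infinite. An isometry of $\Oi$ with range $p_0$ shows that $f\sim f_0$ in $N$. For $i\geq1$ we have $f_i\precsim f$ by \eqref{eqn:intertwiner}. Moreover $[f_i]=0$ in $K_0(N)$, because $f_i$ is the unit of a copy of $(q_i+p_i)\Oi(q_i+p_i)$ in $N$. Thus $f$ and $1-f=\sum_{i\geq0}f_i$ are full properly infinite projections with the same $K_0$-class. By a theorem of Cuntz \cite[Proposition 4.1.4]{Ro} they are equivalent in $N$. The nonzero entry of a partial isometry between them is the unitary we need.
\end{proof}

The element $K$ in the following proof is a version of Popescu's Poisson kernel \cite{Po}.

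\begin{lemma}\label{lem:domination}
Let $E$ be equivariant and let $\pi,\pi'\colon\cT^+(E)\to M$ be unital equivariant $*$-homomorphisms that agree on $B^+$. Then $\pi'$ dominates $\pi$.
\end{lemma}
\begin{proof}
Put $R=\pi\circ S$ and $T=\pi'\circ S$. Fix $n\in\N$ and $0<r<1$. Let $E_n=\operatorname{span}(e_1,\dots,e_n)\otimes(B^+\oplus E)$. By Kasparov's stabilisation theorem there are $\zeta_i\in E_n$ with $\sum_i\zeta_i\langle\zeta_i,\xi\rangle=\xi$ for all $\xi\in E_n$, and the rows $(R(\zeta_i))_i$ and $(T(\zeta_i))_i$ are contractions.

Let $N\subset M^{**}$ be the algebra of invariant elements that commute with $\pi(B^+)$. The sum $p=\sum_iR(\zeta_i)R(\zeta_i)^*$ is the smallest projection in $M^{**}$ with $pR(\xi)=R(\xi)$ for all $\xi\in E_n$. Hence $p\in N$. For $c\in N$ let
\[
  \Lambda(c)=\sum_iT(\zeta_i)\,c\,R(\zeta_i)^*\ .
\]
Then $\|\Lambda(c)\|\leq\|c\|$, and for $\xi\in E_n$ we have
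\[
  \Lambda(c)p=\Lambda(c)\ ,\qquad\Lambda(c)R(\xi)=T(\xi)c\ ,\qquad T(\xi)^*\Lambda(c)=cR(\xi)^*\ .
\]
The first two equations determine $\Lambda(c)$. They are also satisfied by $\beta_g(\Lambda(c))$ and by the conjugates of $\Lambda(c)$ under unitaries of $\pi(B^+)$. Thus $\Lambda(N)\subset N$.

The isometry $W=T(e_{n+1}\otimes1)$ lies in $N$ and satisfies $T(E_n)^*W=0$. As $r\Lambda$ is a strict contraction, there is $K\in N$ with
\[
  K=W(1-r^2p)^{1/2}+r\Lambda(K)\ .
\]
The two summands have orthogonal ranges, so
\[
  1-K^*K=r^2\big(p-\Lambda(K)^*\Lambda(K)\big)=r^2\sum_iR(\zeta_i)(1-K^*K)R(\zeta_i)^*\ .
\]
Taking norms gives $K^*K=1$. Also $T(\xi)^*K=rKR(\xi)^*$ for $\xi\in E_n$. If $x$ is a monomial \eqref{eqn:monomial} whose vectors lie in $E_n$, we conclude that
\[
  K^*\pi'(x)K=r^{k+l}\pi(x)\ .
\]
By Kaplansky's theorem there is a net of contractions $c_\lambda\in M$ that converges $*$-strongly to $K$. Then $c_\lambda^*\pi'(x)c_\lambda\to r^{k+l}\pi(x)$ and $c_\lambda^*\beta_g(c_\lambda)\to1$ weakly in $M$. By the Hahn--Banach theorem, convex combinations of these expressions approximate their limits in norm, simultaneously for finitely many $x$ and $g$. Letting $n\to\infty$ and $r\to1$ proves the lemma.
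\end{proof}

\begin{theorem}\label{thm:uniqueness}
In the situation of Lemma~\ref{lem:domination} we have $\pi\otimes1_{\Oi}\approx_\bF\pi'\otimes1_{\Oi}$.
\end{theorem}
\begin{proof}
By Lemmas~\ref{lem:homotopy} and \ref{lem:domination} and since $\Oi\otimes\Oi\cong\Oi$, it is enough to join $R\otimes1$ and $T\otimes1$ by a pointwise continuous path of equivariant representations of $E^+$ in $M\otimes\Oi$. Two representations $R_0,R_1$ with orthogonal ranges are joined by the path $\cos(t)R_0+\sin(t)R_1$.

Let $j$ be a non-unitary isometry of $\ell^2$ that is joined to the identity by a strongly continuous path of isometries. Then $R\otimes1$ is joined to $Rj\otimes1$, and $T\otimes1$ to $Tj\otimes1$. Let $\zeta$ be a unit vector orthogonal to the range of $j$, and define equivariant representations
\[
  R'(\xi)=R(\zeta\otimes1)R(\xi)\otimes v_1\ ,\qquad T'(\xi)=T(\zeta\otimes1)T(\xi)\otimes v_2\ .
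\]
Neighbours in the list $Rj\otimes1,\ R',\ T',\ Tj\otimes1$ have orthogonal ranges.
\end{proof}

\begin{corollary}\label{cor:determined}
Two isomorphisms $\Psi,\Psi'\colon\cT(E)\otimes\Oi\to C$ are approximately unitarily equivalent if their restrictions to $B\otimes\Oi$ are.
\end{corollary}
\begin{proof}
Both maps extend to unital maps $\cT^+(E\otimes\Oi)\to M(C)\subset M(C)_\infty$. After conjugating one of them by a unitary of $M(C)_\infty$, they agree on $(B\otimes\Oi)^+$. Apply Theorem~\ref{thm:uniqueness} with trivial actions, and then \eqref{eqn:cancel}.
\end{proof}

\subsection{Induced correspondences}
Let $E$ be a correspondence over $B$ and let $\varphi\colon B\to B'$ be an isomorphism. We denote by $\varphi_*E$ the correspondence over $B'$ with elements $[\varphi,\xi]$ for $\xi\in E$, where
\[
  \varphi(a)[\varphi,\xi]\varphi(b)=[\varphi,a\xi b]\ ,\qquad
  \langle[\varphi,\xi],[\varphi,\eta]\rangle=\varphi\langle\xi,\eta\rangle\ .
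\]
If $B$ carries an $\omega$-action $(\beta,u)$, we abbreviate $[\beta_g,\xi]$ to $[g,\xi]$ and define
\begin{equation}\label{eqn:Ind}
  \Ind E=\bigoplus_{g\in\Gamma}(\beta_g)_*E\ ,\qquad V_g[h,\xi]=u_{g,h}\,[gh,\xi]\,u_{g,h}^*\ .
\end{equation}
This is an equivariant correspondence. Since $\omega$ is scalar, we have $V_gV_h\zeta=u_{g,h}(V_{gh}\zeta)u_{g,h}^*$ for all $\zeta\in\Ind E$. Hence $(\beta,u)$ extends to an $\omega$-action on
\[
  \cP(B,E)=\cT(\Ind E)\otimes\Oi\ .
\]
Suppose that one of $(B,\beta)$ and $(C,\gamma)$ is an action and the other is an $\omega$-action. Then $[g,\xi\otimes c]\mapsto[g,\xi]\otimes\gamma_g(c)$ is an equivariant isomorphism $\Ind(E\otimes C)\to(\Ind E)\otimes C$. This gives an identification of $\omega$-actions
\begin{equation}\label{eqn:tensor}
  \cP(B\otimes C,E\otimes C)=\cP(B,E)\otimes C\ .
\end{equation}

We say that $E'$ is \emph{weakly contained} in $E$ if there are maps $j_n\colon E'\to\ell^2\otimes E$ with $\langle j_n\xi,b\,j_n\eta\rangle\to\langle\xi,b\eta\rangle$ for all $\xi,\eta\in E'$ and $b\in B^+$.

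\begin{theorem}\label{thm:weak}
Let $B$ be a separable $C^*$-algebra with an $\omega$-action. If $E'$ is weakly contained in $E$, then the inclusion $\cP(B,E)\to\cP(B,E\oplus E')$ is an approximate cocycle conjugacy.
\end{theorem}
\begin{proof}
Let $T_1=\cT^+(\Ind E)\subset T_2=\cT^+(\Ind E\oplus\Ind E')$. Write $j_n\xi=\sum_le_l\otimes j_{n,l}\xi$ and fix a bijection $\nu\colon\N^2\to\N$. For $\xi\in E'$ put
\[
  R(e_k\otimes[g,\xi])=\Big(S\Big(\sum_le_{n+\nu(k,l)}\otimes[g,j_{n,l}\xi]\Big)\Big)_n\in(T_1)_\infty\ .
\]
For vectors $\zeta,\zeta'$ of this form and $b\in B^+$ we have $R(\zeta)^*bR(\zeta')=\langle\zeta,b\zeta'\rangle$. Hence $R$ extends to a representation of $\ell^2\otimes\Ind E'$, and it is equivariant by \eqref{eqn:Ind}. Because of the shift by $n$, its range is orthogonal to $S((\Ind E)^+)$. Thus $S\oplus R$ defines a unital equivariant $*$-homomorphism $\rho\colon T_2\to(T_1)_\infty$ that is the identity on $T_1$.

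Apply Theorem~\ref{thm:uniqueness} to $\rho$ and the inclusion $T_2\to(T_2)_\infty$, and lift the resulting unitaries. This yields unitaries $z_n\in T_2\otimes\Oi$ with
\[
  \|\beta_g(z_n)-z_n\|\to0\ ,\quad\|[z_n,x]\|\to0\ ,\quad\operatorname{dist}(z_n^*yz_n,T_1\otimes\Oi)\to0
\]
for $g\in\Gamma$, $x\in T_1\otimes1$ and $y\in T_2\otimes1$. Write $\Oi=\bigotimes_\N\Oi$ and move the second leg of $z_n$ to the $n$-th factor. Then the same limits hold for all $x\in T_1\otimes\Oi$ and $y\in T_2\otimes\Oi$.

By Elliott's one-sided intertwining \cite[Proposition 2.3.5]{Ro} and its proof, we may pass to a subsequence such that, for $Z_n=z_1\cdots z_n$, the maps $\Ad_{Z_n}$ converge on $T_1\otimes\Oi$ to an isomorphism onto $T_2\otimes\Oi$. We may also assume that $\sum_n\|\beta_g(z_n)-z_n\|<\infty$ for each $g$. Then $Z_n\beta_g(Z_n^*)$ converges in norm. The isomorphism is a limit of inner perturbations of the inclusion, so it matches the ideals generated by $B\otimes\Oi$ on the two sides. These ideals are $\cP(B,E)$ and $\cP(B,E\oplus E')$.
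\end{proof}

\begin{corollary}\label{cor:transport}
Let $(\varphi,w)\colon(B,\beta,u)\to(B',\beta',u')$ be a cocycle conjugacy and let $\varphi_0\approx\varphi$ be an isomorphism. For each correspondence $E$ over $B$ there is a cocycle conjugacy
\[
  \cP(B,E)\to\cP(B',(\varphi_0)_*E)
\]
whose underlying isomorphism $\Psi$ satisfies $\Psi|_{B\otimes\Oi}\approx\varphi_0\otimes\id$.
\end{corollary}
\begin{proof}
By \eqref{eqn:cc} the map $[g,\xi]\mapsto w_g[g,[\varphi,\xi]]w_g^*$ is an isomorphism $\Ind E\to\Ind\varphi_*E$ over $\varphi$ that intertwines $V_g$ with $w_gV_g(\cdot)w_g^*$. So $(\varphi\otimes\id,w\otimes1)$ extends to a cocycle conjugacy $\cP(B,E)\to\cP(B',\varphi_*E)$.

If $\Ad_{z_n}\varphi_0\to\varphi$, then the maps $[\varphi,\xi]\mapsto z_n[\varphi_0,\xi]z_n^*$ show that $\varphi_*E$ is weakly contained in $(\varphi_0)_*E$. The converse holds by symmetry. By Theorem~\ref{thm:weak} both inclusions
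\[
  \cP(B',\varphi_*E)\longrightarrow\cP(B',\varphi_*E\oplus(\varphi_0)_*E)\longleftarrow\cP(B',(\varphi_0)_*E)
\]
are approximate cocycle conjugacies. They agree on $B'\otimes\Oi$, which gives the last assertion.
\end{proof}

\section{The model action associated to an exact group}\label{sec:model}
For the rest of the paper $\Gamma$ is exact. We use the dynamical Kirchberg--Phillips theorem in the following form.

\begin{theorem}[{\cite[Proposition 3.15, Theorems 5.8 and 6.2]{GS}}]\label{thm:GS}
Consider two amenable outer actions of $\Gamma$ on Kirchberg algebras.
\begin{enumerate}[(i)]
\item If the algebras are stable and the actions are $KK^\Gamma$-equivalent, then the actions are cocycle conjugate.
\item If the algebras are unital, then each unital equivariant $*$-homomorphism between them that is a $KK^\Gamma$-equivalence is an approximate cocycle conjugacy.
\end{enumerate}
\end{theorem}

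Let $Y$ be a compact metrisable $\Gamma$-space, and let $(y_i)$ be a dense sequence in which each term recurs infinitely often. Let $\cD(Y)$ be the universal unital $C^*$-algebra generated by $C(Y)$ and isometries $s_{g,i}$, for $g\in\Gamma$ and $i\in\N$, that have orthogonal ranges and satisfy
\[
  fs_{g,i}=f(gy_i)s_{g,i}\qquad(f\in C(Y))\ .
\]
The group acts by translation on $C(Y)$ and on the index $g$. This is the construction of Pimsner \cite{Pi} and Kumjian \cite{Ku}. By the proof of \cite[Theorem 2.1]{Me}, $\cD(Y)$ is a Kirchberg algebra, the action is outer, and $C(Y)\to\cD(Y)$ is a $KK^\Gamma$-equivalence. If $Y$ is amenable, then so is the action on $\cD(Y)$ by \cite[Theorem 6.1]{OS}.

Following Higson \cite{Hi}, we fix a compact \emph{convex} metrisable space $Y$ with an amenable affine action, for example the probability measures on a compact metrisable amenable $\Gamma$-space. If $\Gamma$ is amenable, $Y$ may be a point. The action $\delta$ on $\cD=\cD(Y)$ is our \emph{model action}. Since $Y$ is contractible, $\cD\cong\Oi$. The restriction of $\delta$ to a subgroup is a model action for that subgroup.

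\begin{lemma}\label{lem:ssa}
If a compact metrisable $\Gamma$-space $Y_0$ maps equivariantly to $Y$, then $1\otimes\id\colon\cD(Y_0)\to\cD\otimes\cD(Y_0)$ is an approximate cocycle conjugacy.
\end{lemma}
\begin{proof}
The space $Y_0$ is amenable. By convexity the projection $Y\times Y_0\to Y_0$ is an equivariant homotopy equivalence. So Theorem~\ref{thm:GS}(ii) applies.
\end{proof}

The case $Y_0=Y$ says that $\delta$ is strongly self-absorbing in the sense of \cite[Definition 5.3]{Sz4}, which is called semi-strongly self-absorbing in \cite{Sz1,Sz2,Sz3}. By Theorem~\ref{thm:GS}(ii) it also absorbs the trivial action on $\Oi$, so it is unitarily regular \cite{Sz2}. Both statements remain true for $\delta$ as an action of $\bF$.

\subsection{Absorbing actions}
An $\omega$-action $\beta$ of $\Gamma$, or of a subgroup, is called \emph{absorbing} if it is cocycle conjugate to $\delta\otimes\beta$.

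\begin{prop}\label{prop:absorbing}
For an $\omega$-action $\beta$ on a separable $C^*$-algebra $B$ the following are equivalent.
\begin{enumerate}[(i)]
\item $\beta$ is absorbing.
\item There is a unital equivariant $*$-homomorphism $\cD\to F(B)$.
\item $1\otimes\id\colon B\to\cD\otimes B$ is an approximate cocycle conjugacy.
\end{enumerate}
These conditions pass to equivariant quotients, extensions and inductive limits. They hold for $\beta$ if and only if they hold for $\beta\otimes\id_\bK$.
\end{prop}
\begin{proof}
For actions of $\bF$ all of this is due to Szab\'o. The equivalence of (i) and (ii) is \cite[Theorem 4.7]{Sz1}, the implication from (ii) to (iii) is \cite[Theorem 2.2]{Sz3}, and the permanence properties are the subject of \cite{Sz2}. As $\bF$ is free, a cocycle conjugacy of $\omega$-actions gives one of $\bF$-actions. Conditions (ii) and (iii) only involve the action of $\bF$, and (iii) implies (i) by Lemma~\ref{lem:limit}.
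\end{proof}

\begin{lemma}\label{lem:fibrewise}
A locally trivial $\omega$-cocycle $\sigma$ over $X$ is absorbing if and only if all its isotropy actions are absorbing.
\end{lemma}
\begin{proof}
Evaluation at $x$ gives a unital $\Gamma_x$-equivariant map $F(C_0(X,A))\to F(A)$, which proves one direction.

For the converse let $x\in X$ and $H=\Gamma_x$. Using a small slice at $x$, we find an invariant open neighbourhood $U$, an equivariant map $q\colon U\to\Gamma/H$ with $q(x)=H$, and a cocycle $\tau$ over $\Gamma/H$ with $\sigma|_U\cong q^*\tau$. The $\Gamma$-algebra $F(c_0(\Gamma/H,A))=\prod_{\Gamma/H}F(A)$ is coinduced from the isotropy action of $H$ on $F(A)$. So $\tau$ satisfies condition (ii) above. The cocycle $q^*\tau$ is a quotient of $C_0(U)\otimes\tau$, hence $\sigma|_U$ is absorbing. Countably many such sets $U$ cover $X$, and the permanence properties finish the proof.
\end{proof}

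We call an $\omega$-action on a separable algebra $A$ \emph{amenable} if every unital $\Gamma$-$C^*$-algebra admits an equivariant unital completely positive map to $F(A)$. By \cite[Theorem 4.4]{OS} this is the usual notion for actions, and hence for cocycle actions after stabilisation. It is automatic if $\Gamma$ is amenable.

\begin{prop}\label{prop:Kirchberg}
An $\omega$-action $\alpha$ on a unital Kirchberg algebra $A$ is absorbing if and only if it is amenable and $\alpha_g$ is outer for all $g\neq1$.
\end{prop}
\begin{proof}
If $\alpha$ is absorbing, then $\cD$ and $F(\cD)$ map unitally and equivariantly to $F(A)$. This gives outerness and amenability.

For the converse we may replace $F(A)$ by its version $F$ for a free ultrafilter, which is purely infinite and simple \cite[Proposition 3.4]{KP}. By amenability and reindexing there are equivariant unital completely positive maps $\phi_1,\phi_2,\ldots\colon C(Y)\to F$ with mutually commuting ranges. The averages $\psi_n=\frac1n\sum_{k\leq n}\phi_k$ satisfy
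\[
  \|[\psi_n(f),\psi_n(f')]\|\leq\tfrac2n\|f\|\,\|f'\|\ .
\]
A diagonal argument gives an equivariant unital completely positive map $C(Y)\to F$ with commutative range. This range generates an invariant subalgebra $C(Y_0)\subset F$. We obtain an equivariant map $Y_0\to\Prob(Y)$, and by taking barycentres an equivariant map $Y_0\to Y$.

Let $(y_i)$ be the sequence in $Y_0$ that defines $\cD(Y_0)$. Every nonzero hereditary subalgebra of $F$ contains the range projection of an isometry. Applying this to bump functions at $y_i$, and using a diagonal argument, we find isometries $t_i\in F$ with $ft_i=f(y_i)t_i$ for $f\in C(Y_0)$. By outerness and \cite[Lemma 3.4]{IM10} there is a nonzero projection $p\in F$ whose translates are mutually orthogonal. Choose isometries $r_i\in F$ with orthogonal ranges below $p$. After reindexing we may assume that they commute with $C(Y_0)$. Then $s_{g,i}\mapsto\alpha_g(r_it_i)$ defines a unital equivariant map $\cD(Y_0)\to F$.

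By Lemma~\ref{lem:ssa} and Proposition~\ref{prop:absorbing}, $\cD$ maps unitally and equivariantly to $\cD(Y_0)_\infty$. A final diagonal argument gives such a map $\cD\to F$.
\end{proof}

\subsection{A proper model}
The following theorem is due to Higson and Kasparov \cite{HK} if $Y$ is a point (see \cite[Theorem 3.2]{Me}). In general it is Tu's theorem \cite{Tu} for the amenable groupoid $\Gamma\ltimes Y$, in the form recalled in \cite{PY}. Tu's algebra is a field of nuclear algebras over a proper $\Gamma\ltimes Y$-space, and such a space maps equivariantly to $X$.

\begin{theorem}[\cite{HK,Tu}]\label{thm:Tu}
There is a separable nuclear $\Gamma$-$C^*$-algebra $P$ that is $KK^\Gamma$-equivalent to $C(Y)$ and has a nondegenerate equivariant $*$-homomorphism from $C_0(X)$ to the centre of $M(P)$.
\end{theorem}

Represent $P$ faithfully and nondegenerately on a separable Hilbert space $\cH$. Let $L=\cH\otimes P$ be the correspondence over $P$ with left action on $\cH$, and put
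\[
  Q=\cP(P,L)\ .
\]

\begin{lemma}\label{lem:Q}
Let $A$ be separable, stable and $\Oi$-stable. There is an isomorphism $\kappa\colon A\to Q\otimes A$ with the following properties.
\begin{enumerate}[(i)]
\item $\kappa\theta\approx(\id_Q\otimes\theta)\kappa$ for all $\theta\in\Aut(A)$.
\item For each absorbing $\omega$-cocycle $\sigma$ with fibre $A$, over any $Z$, there is an isomorphism $\sigma\to Q\otimes\sigma$ all of whose fibre maps are $\approx\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first show that $\cT(\Ind L)$ is simple. Let $W_n=S(e_n\otimes1)$. Checking on monomials shows that $W_n^*xW_n$ converges to the compression of $x\in\cT(\Ind L)$ to the degree zero summand $P$ of the Fock module. This summand is cyclic and the Fock representation is faithful. Hence every nonzero ideal $J$ contains a nonzero positive $a\in P$. Since $\langle h\otimes b,a(h\otimes b')\rangle=\langle h,ah\rangle b^*b'$ in $L$, it follows that $J$ contains $P$. So $J$ is the whole algebra.

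The algebra $Q$ is nuclear by \cite[Theorem 4.6.25]{BO}, and $P\to Q$ is a $KK^\Gamma$-equivalence by \cite[Theorem 4.4 and Remark 4.10]{Pi}. Thus $Q\otimes\cD^s$ is a stable Kirchberg algebra with an amenable outer action. It is $KK^\Gamma$-equivalent to $\cD\otimes\cD$, and hence to $\cD$. Theorem~\ref{thm:GS}(i) provides a cocycle conjugacy $\chi\colon\cD^s\to Q\otimes\cD^s$.

Let $\mu\colon A\to\cD^s\otimes A$ be an isomorphism with $\mu\approx(a\mapsto1\otimes e_{11}\otimes a)$, and define
\[
  \kappa=(\id_Q\otimes\mu)^{-1}(\chi\otimes\id_A)\,\mu\ .
\]
We have $\mu\theta\approx(\id\otimes\theta)\mu$, which gives (i). By Proposition~\ref{prop:absorbing}(iii) and Lemma~\ref{lem:stable} there is a cocycle conjugacy $\sigma\to\cD^s\otimes\sigma$ whose underlying map is $\approx(f\mapsto1\otimes e_{11}\otimes f)$. It is therefore $C_0(Z)$-linear, with all fibre maps $\approx\mu$. Using it in place of $\mu$ in the formula for $\kappa$ gives (ii).
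\end{proof}

\section{Cohomology over the classifying space for proper actions}\label{sec:main}
\begin{definition}
Let $H^1_{\delta,\omega}(\Gamma,\cG_A)$ be the set of cocycle conjugacy classes of absorbing $\omega$-actions on $A$. Let $H^1_{\delta,\omega}(\Gamma\ltimes X,\cG_A)$ be the set of isomorphism classes of locally trivial $\omega$-cocycles over $X$ with fibre $A$ and absorbing isotropy actions.
\end{definition}

Both sets are empty unless $A$ is $\Oi$-stable, so we assume that it is. We will construct an inverse of the map $\alpha\mapsto\alpha_X$. The first step explains the role of flatness.

\begin{lemma}\label{lem:flat}
Let $Z$ be contractible, let $z_0\in Z$, and let $\theta$ be the automorphism of $C_0(Z,A)$ given by a flat family. Then $\theta\approx\id\otimes\theta_{z_0}$.
\end{lemma}
\begin{proof}
A contraction of $Z$ gives a point-norm continuous path $(\theta^t)$ from $\theta$ to $\id\otimes\theta_{z_0}$, in which all fibre maps $\theta^t_z$ are approximately unitarily equivalent. Fix $s,t$, a number $\varepsilon>0$ and finitely many $f\in C_c(Z,A)$, supported in a compact set $K$. There are open sets $U_1,\dots,U_m$ covering $K$ and unitaries $a_j\in M(A)$ such that
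\[
  \|a_j^*\,\theta^s_z(f(z))\,a_j-\theta^t_z(f(z))\|<\varepsilon\qquad(z\in U_j)\ .
\]
Add $U_0=Z\setminus K$ and $a_0=1$. Let $(h_j)$ be a subordinate partition of unity and put $c_j=h_j^{1/2}a_j$. Then $\sum_jc_j^*c_j=1$ and $\|\sum_jc_j^*\theta^s(f)c_j-\theta^t(f)\|\leq\varepsilon$. So the unital extensions $C_0(Z,A)^+\to M(C_0(Z,A))$ of the maps $\theta^t$ dominate each other, for the trivial actions. Now use Lemma~\ref{lem:homotopy} and \eqref{eqn:cancel}.
\end{proof}

Let $Z$ be a point or $X$, and let $\sigma$ be an $\omega$-cocycle over $Z\times X$ with fibre $A$. The algebra $C_0(Z)\otimes P$ is a nuclear $C_0(Z\times X)$-algebra. The diagonal $\omega$-action descends to the balanced tensor product
\[
  B_\sigma=(C_0(Z)\otimes P)\otimes_{C_0(Z\times X)}C_0(Z\times X,A)=C_0(Z)\otimes P\otimes A\ .
\]
We define an $\omega$-action
\[
  \cI(\sigma)=\cP(B_\sigma,\ C_0(Z)\otimes L\otimes A)\ .
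\]
For a cocycle $\tau$ over $Z$ and a cocycle $\tau'$ over $X$, equation \eqref{eqn:tensor} gives
\begin{equation}\label{eqn:Fubini}
  \cI(p_1^*\tau)=Q\otimes\tau\ ,\qquad\cI(p_2^*\tau')=C_0(Z)\otimes\cI(\tau')\ ,
\end{equation}
where $p_1,p_2$ are the projections of $Z\times X$.

\begin{lemma}\label{lem:I}
Let $(\theta,w)\colon\sigma\to\sigma'$ be an isomorphism of $\omega$-cocycles over $Z\times X$ with fibre $A$, and let $\theta_0$ be one of its fibre maps. There is a cocycle conjugacy $\cI(\sigma)\to\cI(\sigma')$ whose underlying isomorphism $\Psi$ is $C_0(Z)$-linear and satisfies
\begin{equation}\label{eqn:restriction}
  \Psi|_{C_0(Z)\otimes P\otimes A\otimes\Oi}\approx\id\otimes\id\otimes\theta_0\otimes\id\ .
\end{equation}
\end{lemma}
\begin{proof}
The pair $(\theta,w)$ induces a cocycle conjugacy $B_\sigma\to B_{\sigma'}$. Multipliers of $C_0(Z\times X,A)$ act as multipliers of $B_{\sigma'}$ that commute with $C_0(Z)\otimes P$. So by Lemma~\ref{lem:flat} the underlying isomorphism is approximately unitarily equivalent to $\varphi_0=\id\otimes\id\otimes\theta_0$. The map $\varphi_0$ carries the correspondence $C_0(Z)\otimes L\otimes A$ to an isomorphic one. Corollary~\ref{cor:transport} now gives $\Psi$ with \eqref{eqn:restriction}. In particular $\Psi$ is $C_0(Z)$-linear on a nondegenerate subalgebra, and hence everywhere.
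\end{proof}

For unital $A$ let $\Aut_0(A^s)$ be the group of automorphisms that preserve the homotopy class of $1\otimes e_{11}$, as in \cite{GIP}. It is a union of classes modulo $\approx$.

\begin{lemma}\label{lem:unital}
Let $A$ be unital and let $Z$ be a point or $X$.
\begin{enumerate}[(i)]
\item An $\omega$-action on $A^s$ with values in $\Aut_0(A^s)$ is cocycle conjugate, through the identity map, to $\alpha\otimes\id_\bK$ for an $\omega$-action $\alpha$ on $A$.
\item Let $\sigma,\sigma'$ be $\omega$-cocycles over $Z$ with fibre $A$. An isomorphism $\sigma\otimes\id_\bK\to\sigma'\otimes\id_\bK$ with fibre maps $\theta_z\in\Aut_0(A^s)$ gives an isomorphism $\sigma\to\sigma'$ with fibre maps $\bar\theta_z$ such that $\bar\theta_z\otimes\id\approx\theta_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \cite[Lemma 4.13]{GIP}, the surjection $(\bar\theta,v)\mapsto\Ad_v(\bar\theta\otimes\id)$ from $\Aut(A)\times UM(A^s)$ to $\Aut_0(A^s)$ is a Hurewicz fibration. Since $Z$ is contractible, each continuous family in $\Aut_0(A^s)$ has the form $\Ad_{v_z}(\bar\theta_z\otimes\id)$ with $\bar\theta$ continuous and $v$ strictly continuous. Cutting down by $1\otimes e_{11}$ shows that two automorphisms of $A$ are approximately unitarily equivalent if their stabilisations are. So $\bar\theta$ is flat if the given family is.

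In (i) we can therefore perturb all automorphisms to the form $\alpha_g\otimes\id$. In (ii) we replace $(\theta,w)$ by $(\Ad_{v^*}\theta,\ v^*w_\bullet(\sigma'_\bullet\otimes\id)(v))$. In both cases the accompanying unitaries then commute with $1\otimes\bK$, so they take values in $A\otimes1$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a countable exact group, let $\omega\in Z^3(\Gamma,\bT)$, and let $A$ be a separable $C^*$-algebra that is unital or stable. Then
\[
  H^1_{\delta,\omega}(\Gamma,\cG_A)\to H^1_{\delta,\omega}(\Gamma\ltimes X,\cG_A)\ ,\qquad[\alpha]\mapsto[\alpha_X]
\]
is a bijection. More precisely:
\begin{enumerate}[(i)]
\item If $\alpha,\beta$ are absorbing $\omega$-actions on $A$ and $(\theta,w)\colon\alpha_X\to\beta_X$ is an isomorphism, then there is a cocycle conjugacy $\alpha\to\beta$ whose underlying automorphism is approximately unitarily equivalent to the maps $\theta_x$.
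\item If $\sigma$ is a locally trivial $\omega$-cocycle over $X$ with fibre $A$ and absorbing isotropy actions, then there are an absorbing $\omega$-action $\alpha$ on $A$ and an isomorphism $\alpha_X\to\sigma$ with approximately inner fibre maps.
\end{enumerate}
\end{theorem}
\begin{proof}
Suppose first that $A$ is stable.

For (i) let $Z$ be a point. Lemma~\ref{lem:I} and \eqref{eqn:Fubini} give a cocycle conjugacy $\Psi\colon Q\otimes\alpha\to Q\otimes\beta$. By \eqref{eqn:restriction} and Corollary~\ref{cor:determined} we have $\Psi\approx\id_Q\otimes\theta_x$. Compose $\Psi$ with the cocycle conjugacies $\alpha\to Q\otimes\alpha$ and $Q\otimes\beta\to\beta$ of Lemma~\ref{lem:Q}. The underlying automorphism of the result is approximately unitarily equivalent to $\kappa^{-1}(\id_Q\otimes\theta_x)\kappa\approx\theta_x$.

For (ii) let $Z=X$. By Proposition~\ref{prop:symmetric} we have $p_2^*\sigma\cong p_1^*\sigma$. Lemma~\ref{lem:I} and \eqref{eqn:Fubini} give a $C_0(X)$-linear cocycle conjugacy
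\[
  \Psi\colon C_0(X)\otimes\cI(\sigma)\to Q\otimes\sigma\ .
\]
Evaluate \eqref{eqn:restriction} at the points of $X$. This shows that the fibre maps $\Psi_x\colon\cI(\sigma)\to Q\otimes A$ have approximately unitarily equivalent restrictions to $P\otimes A\otimes\Oi$. By Corollary~\ref{cor:determined} the family $(\Psi_x)$ is flat. Now $\sigma$ is absorbing by Lemma~\ref{lem:fibrewise}, so Lemma~\ref{lem:Q} yields isomorphisms of $\omega$-cocycles
\[
  \cI(\sigma)_X\cong Q\otimes\sigma\cong\sigma\ .
\]
The $\omega$-action $\delta\otimes\cI(\sigma)$ is absorbing, and $(\delta\otimes\cI(\sigma))_X\cong\delta\otimes\sigma\cong\sigma$ by Proposition~\ref{prop:absorbing}(iii). Let $\alpha$ be the transport of $\delta\otimes\cI(\sigma)$ to $A$ along one fibre map of this isomorphism. The resulting isomorphism $\alpha_X\to\sigma$ is the identity in one fibre. As $X$ is connected, it is approximately inner in all of them.

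Now let $A$ be unital and apply the above to $A^s$. In (i) we get a cocycle conjugacy between the stabilisations whose automorphism is $\approx\theta_x\otimes\id$. This automorphism lies in $\Aut_0(A^s)$, so Lemma~\ref{lem:unital}(ii) applies. In (ii) we get an absorbing $\omega$-action on $A^s$ whose automorphisms are $\approx\sigma_{g,x}\otimes\id$. They lie in $\Aut_0(A^s)$, and the two parts of Lemma~\ref{lem:unital} complete the proof.
\end{proof}

\section{Classifying spaces}\label{sec:classifying}
In this section $A$ is unital, separable and $\Oi$-stable, and $\omega=1$ unless stated otherwise. Let $G$ be the group $\Aut_0(A^s)$ with the topology of $\Aut^\flat(A^s)$.

An action $\rho\colon H\to G$ of a finite subgroup $H\leq\Gamma$ is called \emph{regular} if there is a projection $p\in M(A^s)$ with $p\sim1$ and $\sum_{h\in H}\rho_h(p)=1$. Let $\cR$ be the set of all regular absorbing actions of finite subgroups through $G$. Regularity and absorption are preserved by restriction and conjugation. Each $\rho\in\cR$ defines a $\Gamma$-equivariant principal $G$-bundle $E_\rho=\Gamma\times_HG$ over $\Gamma/H$.

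\begin{definition}
Let $E_\Gamma\cG_A$ be the Milnor join of countably many copies of $\coprod_{\rho\in\cR}E_\rho$. The $\Gamma$-space $B_\Gamma\cG_A=E_\Gamma\cG_A/G$ is the \emph{equivariant classifying space} of $\cG_A$.
\end{definition}

Call a $\Gamma$-equivariant principal $G$-bundle over $X$ \emph{admissible} if it is a pullback of some $E_\rho$ over each member of an invariant open cover. The usual argument for join constructions \cite[Sections I.6 and I.8]{tD} identifies $[X,B_\Gamma\cG_A]^\Gamma$ with the set of isomorphism classes of admissible bundles. Indeed, a countable invariant partition of unity assembles the local bundle maps to a bundle map into the join. Any two such bundle maps are homotopic, and homotopic maps have isomorphic pullbacks.

Let $(\alpha,u)$ be an absorbing cocycle action on $A$. Write $\bK=\bK(\ell^2\Gamma\otimes\ell^2)$, let $e_{g,h}$ be the matrix units on $\ell^2\Gamma$, and put
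\[
  \alpha^s_g=\Ad_{a_g}(\alpha_g\otimes\id)\ ,\qquad a_g=\sum_{h\in\Gamma}u_{g,h}^*\otimes e_{gh,h}\otimes1\ .
\]
This is the Packer--Raeburn stabilisation \cite{PR}. It is a genuine action through $G$ and a cocycle perturbation of $\alpha\otimes\id_\bK$. It permutes the projections $1\otimes e_{h,h}\otimes1$ by translation, so its restrictions to finite subgroups lie in $\cR$. Hence $X\times G$, with $\Gamma$ acting diagonally through $\alpha^s$, is an admissible bundle. We denote it by $\xi_\alpha$.

Since $X$ is contractible, every admissible bundle can be written as $X\times G$. The action of $\Gamma$ is then given by a cocycle $\rho$ over $X$ with fibre $A^s$, values in $G$ and $u=1$. This cocycle is locally trivial and has absorbing isotropy actions. Isomorphisms of bundles are the isomorphisms $(\theta,1)$ of cocycles with $\theta_x\in G$.

\begin{lemma}\label{lem:strict}
Let $\rho$ be the cocycle of an admissible bundle $\xi$. If there is an isomorphism $(\theta,w)\colon\rho\to(\alpha^s)_X$ with $\theta_x\in G$, then $\xi\cong\xi_\alpha$.
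\end{lemma}
\begin{proof}
After changing the trivialisation of $\xi$ we may assume that $\theta=\id$. It then suffices to find a strictly continuous map $v\colon X\to UM(A^s)$ with
\begin{equation}\label{eqn:section}
  v(gx)=w_g(gx)\,\alpha^s_g(v(x))\ ,
\end{equation}
because $\Ad_v$ conjugates $(\alpha^s)_X$ to $\rho$. Since $w$ is a $1$-cocycle, \eqref{eqn:section} says that $v$ is an equivariant section for an action of $\Gamma$ on $X\times UM(A^s)$. We construct $v$ by induction over the skeleta. For a cell $\Gamma/H\times D^n$ we have to extend an $H$-equivariant section from $S^{n-1}$ to $D^n$.

The pullback of $\xi$ to $D^n$ is a locally trivial $H$-bundle over a contractible space with trivial action. So the action $\rho$ of $H$ on $C=C(D^n,A^s)$ is conjugate to a constant regular one. Hence there are projections $p\sim1\sim p'$ in $M(C)$ with $\sum_h\rho_h(p)=1=\sum_h\alpha^s_h(p')$. Let $y\in M(C)$ satisfy $y^*y=p'$ and $yy^*=p$. The partial isometry $w_h\alpha_h^s(y)$ has source $\alpha^s_h(p')$ and range $\rho_h(p)$. Therefore
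\[
  v_0=\sum_{h\in H}w_h\,\alpha^s_h(y)
\]
is a unitary, and it satisfies \eqref{eqn:section} for $H$ on $D^n$.

On $S^{n-1}$ the function $v_0^*v$ takes values in the group of $H$-invariant unitaries of $M(A^s)$. This group is contractible in the strict topology. Indeed, the standard contraction of $UM(A^s)$ can be performed with isometries of the factor $\ell^2$, which $\alpha^s$ fixes. So $v_0^*v$ extends to $D^n$, and then so does $v$.
\end{proof}

\begin{theorem}\label{thm:homotopy}
Let $\Gamma$ be a countable exact group and let $A$ be a unital separable $\Oi$-stable $C^*$-algebra. Then $\alpha\mapsto\xi_\alpha$ induces a bijection
\[
  H^1_{\delta,1}(\Gamma,\cG_A)\to[\EG,B_\Gamma\cG_A]^\Gamma\ .
\]
If $\Gamma$ is torsion-free, the target is $[B\Gamma,\cB G]$ and the map is $[\alpha]\mapsto[B\alpha^s]$.
\end{theorem}
\begin{proof}
The map is well defined by Lemma~\ref{lem:strict}. If $\xi_\alpha\cong\xi_\beta$, then $\alpha_X\cong\beta_X$ by Lemma~\ref{lem:unital}(ii). So $\alpha$ and $\beta$ are cocycle conjugate by Theorem~\ref{thm:main}.

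Let $\xi$ be an admissible bundle with cocycle $\rho$. Theorem~\ref{thm:main}(ii) for $A^s$ gives an absorbing cocycle action on $A^s$ whose pullback is isomorphic to $\rho$ with approximately inner fibre maps. This cocycle action takes values in $G$. By Lemma~\ref{lem:unital}(i) we may replace it by $\alpha^s$ for an absorbing cocycle action $\alpha$ on $A$. Then $\xi\cong\xi_\alpha$ by Lemma~\ref{lem:strict}.

If $\Gamma$ is torsion-free, then $\cR$ has one element. Admissible bundles over $X$ are then the same as principal $G$-bundles over $X/\Gamma\simeq B\Gamma$.
\end{proof}

\subsection{Kirchberg algebras}
Let $A$ be a unital Kirchberg algebra. Homotopic automorphisms of $A$ or of $A^s$ are approximately unitarily equivalent \cite{Ph}. So over a locally path-connected space every continuous family of automorphisms is flat, and the bundles above are bundles for the point-norm topology. By Proposition~\ref{prop:Kirchberg} an $\omega$-action of a finite subgroup on $A$ is absorbing exactly when it is outer. Neither side of our classification then refers to $\delta$.

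\begin{corollary}\label{cor:Kirchberg}
Let $A$ be a unital Kirchberg algebra and let $\Gamma$ be a countable amenable group.
\begin{enumerate}[(i)]
\item The map $H^1_{ff}(\Gamma,\cG_A)\to[\EG,B_\Gamma\cG_A]^\Gamma$ is a bijection.
\item For $\omega\in Z^3(\Gamma,\bT)$, the conjugacy classes of injective $\Gamma$-kernels on $A$ with lifting obstruction $[\omega]$ correspond bijectively to the $H^2(\Gamma,\bT)$-orbits of isomorphism classes of locally trivial $\omega$-cocycles over $\EG$ with fibre $A$ and outer isotropy actions. Here a scalar $2$-cocycle acts by multiplying $u$.
\end{enumerate}
Both statements hold for all countable exact groups if one restricts to amenable cocycle actions and kernels.
\end{corollary}
\begin{proof}
Part (i) follows from Theorem~\ref{thm:homotopy} and Proposition~\ref{prop:Kirchberg}. A kernel with obstruction $[\omega]$ has a lifting that is an $\omega$-action. Since $A$ has trivial centre, two $\omega$-actions give conjugate kernels if and only if they are cocycle conjugate after the unitaries of one of them are multiplied by a scalar $2$-cocycle. The bijection of Theorem~\ref{thm:main} commutes with this multiplication, which proves (ii).
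\end{proof}

For torsion-free $\Gamma$ the map in (i) is the transformation \eqref{eqn:GIP}, by \cite[Theorem 4.15 and Remark 4.16]{GIP}. If $A$ is strongly self-absorbing, that transformation respects tensor products and its target is a group \cite[Section 4.2]{GIP}. So \cite[Theorem 4.19]{GIP} is a special case of the corollary. We finish with two examples with torsion.

\begin{remark}
Applied to a finite group $H$, the corollary identifies $H^1_{ff}(H,\cG_A)$ with the $G$-conjugacy classes of regular absorbing actions $H\to G$.

Let $\Gamma=\Gamma_0\times H$ with $\Gamma_0$ amenable and torsion-free. We may take $X=E\Gamma_0$, with $H$ acting trivially. An admissible bundle with isotropy action $\alpha^s$ is the same as a principal bundle over $B\Gamma_0$ for the centraliser $C_G(\alpha^s)$. Hence
\[
  H^1_{ff}(\Gamma_0\times H,\cG_A)\cong\coprod_{[\alpha]\in H^1_{ff}(H,\cG_A)}[B\Gamma_0,\cB C_G(\alpha^s)]\ .
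\]

Next let $\Gamma=H_0*H_1$ be a free product of finite groups and let $X$ be its Bass--Serre tree. Restricting to a fundamental edge shows that an admissible bundle is given by a pair of regular absorbing actions $\rho_i\colon H_i\to G$. Two pairs give isomorphic bundles if and only if their members are conjugate by the two endpoints of a path in $G$. If $A$ is strongly self-absorbing, then $G$ is path-connected \cite[Theorem 2.5]{DP}. In that case restriction is a bijection from the cocycle conjugacy classes of amenable outer cocycle actions of $H_0*H_1$ onto
\[
  H^1_{ff}(H_0,\cG_A)\times H^1_{ff}(H_1,\cG_A)\ .
\]
This covers $PSL_2(\Z)$, and also the infinite dihedral group, for which amenability is automatic.
\end{remark}

\appendix
\section{Proof of Proposition~\ref{prop:symmetric} (homotopy invariance)}\label{appendix}
We adapt the classical argument for numerable bundles. Pull $\sigma$ back along an equivariant homotopy from $p_1$ to $p_2$. This gives a locally trivial $\omega$-cocycle $\tau$ over $Z\times[0,1]$, where $Z=X\times X$, and we have to show that its two ends are isomorphic. An isomorphism of cocycles is given by continuous functions on the base, so isomorphisms can be glued along invariant open covers and finite invariant closed covers.

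Let $(z,t)\in Z\times[0,1]$. Near this point, $\tau$ is isomorphic to a pullback along an equivariant map $q$ to a discrete space. Choose an open set $V\ni z$ and an interval $J$ around $t$ such that $q$ is constant on $V\times J$. Then $q$ does not depend on the second variable on $\Gamma V\times J$. By compactness, $z$ has an invariant open neighbourhood $U$, and there is a subdivision $0=t_0<\dots<t_m=1$, such that $\tau$ is isomorphic to a pullback from $U$ over each $U\times[t_{i-1},t_i]$. Correct these isomorphisms one after another so that they agree over the sets $U\times\{t_i\}$. They then glue to an isomorphism $\Theta^U$ from $\tau|_{U\times[0,1]}$ to a pullback from $U$.

The orbit space $Z/\Gamma$ is second countable, locally compact and Hausdorff. So there is a locally finite invariant partition of unity $(h_n)_{n\geq1}$ on $Z$ such that the support of $h_n$ lies in a set $U_n$ as above. Put $k_n=h_1+\dots+h_n$ and $k_0=0$. Let $\tau_n$ be the pullback of $\tau$ along $\gamma_n(z)=(z,k_n(z))$. Over $U_n$ we have the isomorphism
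\[
  (\gamma_n^*\Theta^{U_n})^{-1}\circ\gamma_{n-1}^*\Theta^{U_n}\colon\tau_{n-1}\to\tau_n\ .
\]
It equals $(\id,1)$ wherever $h_n$ vanishes, so it extends by $(\id,1)$ to all of $Z$. Locally only finitely many of these extensions differ from $(\id,1)$. Their infinite composition is therefore an isomorphism from $\tau|_{Z\times\{0\}}$ to $\tau|_{Z\times\{1\}}$. \qed

\end{document}
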